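\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\al}{\alpha}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\heta}{\widehat{\eta}}
\newcommand{\heps}{\widehat{\varepsilon}}
\newcommand{\RL}{R^{\Lambda}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
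\newcommand{\One}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\haut}{ht}

\begin{document}

\title[Adjunctions and centers of cyclotomic KLR algebras]
{Adjunctions and centers of cyclotomic Khovanov-Lauda-Rouquier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all adjunctions between the restriction and induction functors
of cyclotomic Khovanov-Lauda-Rouquier algebras, and we give generators for all
morphisms between composites of these functors. The main step is a proof of the
center conjecture, for every symmetrizable Cartan datum, every choice of
parameters and every base ring.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov-Lauda (\cite{KL09,KL11}) and Rouquier (\cite{R08}) attached to a
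symmetrizable Cartan datum a family of graded algebras $R(\beta)$, with a
cyclotomic quotient $\RL(\beta)$ for each dominant integral weight $\La$.
Kang and Kashiwara (\cite{KK}) showed that these quotients categorify the
irreducible module of highest weight $\La$. The Chevalley generators act through
restriction and induction functors
$$\E_i\colon\Mod(\RL(\beta+\al_i))\to\Mod(\RL(\beta)),\qquad
\F_i\colon\Mod(\RL(\beta))\to\Mod(\RL(\beta+\al_i)).$$
By construction $\F_i$ is left adjoint to $\E_i$. Kashiwara (\cite{Kas}) proved
that it is also right adjoint, with an explicit unit $\heta$ and counit $\heps$.
Later Brundan (\cite{Br16}) derived this second adjunction inside Rouquier's
$2$-category, and Shan-Varagnolo-Vasserot (\cite{SVV}) used it to construct a
symmetrizing form on $\RL(\beta)$.

These results provide one adjunction. In this paper we find all of them
(Theorem~\ref{th:main}). Every adjunction is obtained from $(\heta,\heps)$ by
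twisting with a polynomial, and $(\heta,\heps)$ is the only homogeneous one up to
a scalar. More generally, every morphism between composites of the $\E_i$ and
$\F_i$ is built from the structure morphisms of the categorical action and from
symmetric polynomials.

For the empty composite, the last assertion is the \emph{center conjecture}: the
center of $\RL(\beta)$ consists of the symmetric polynomials in the generators
$x_k$ and $e(\nu)$. It implies the \emph{indecomposability conjecture}, which says
that $\RL(\beta)$ has only one block over a field (see \cite[Conjecture~3.33]{SVV}
and \cite{HS}). We prove both in full generality, and we compute the graded
dimension of the center (Theorem~\ref{th:center}).

The center conjecture was known in characteristic $0$ for finite type $A$
(Brundan \cite{Br08}) and for finite type $ADE$ (\cite{SVV} and Webster
\cite{Web}). Hu-Lin (\cite{HL}) proved it when $\beta$ is a sum of distinct simple
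roots. The closest earlier work is that of Hu-Mathas-Shi-Webster (\cite{HMSW}).
For a graph without loops, they identify the image of the symmetric polynomials
with the cohomology of a Nakajima quiver variety. They deduce the conjecture in
type $A^{(1)}_{e-1}$ when the characteristic is $0$, prime to $e$, or equal to $e$.
A proof for symmetric Cartan matrices was announced in the preprint \cite{Hu}, but
the later papers \cite{HL,HS,HMSW} treat that case as open.

\medskip
Our proof is algebraic. As in \cite{SVV,HL}, we study traces on $\RL(\beta)$ in
place of central elements. We show that every trace extends to a correlation
function of lattice vertex operators (Proposition~\ref{prop:ext}). The bound on
its poles then forces it to be the iterated residue of a symmetric polynomial.

The description of correlation functions by their restrictions to diagonals is
due to Feigin-Stoyanovsky (\cite{FS}), and their realization by products of level
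one functions follows Georgiev (\cite{Geo}). We adapt these ideas to arbitrary
polynomials $Q_{ij}$ and arbitrary characteristic. The interplay between
non-negative and negative modes was suggested by the theory of free vertex
algebras (\cite{Roi,DM}). Related shuffle algebras occur in \cite{JN,MW}.

\medskip
Section~2 fixes the notation for $R(\beta)$. In Section~3 we recall the results
on $\RL(\beta)$ that we use, and we state our theorems. Section~4 reduces them to
a statement about linear forms (Proposition~\ref{prop:key}). That statement and
the dimension formula are proved in Section~5.

\section{The Khovanov-Lauda-Rouquier algebra}

\subsection{Cartan data}
Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with $I$
finite. We fix a realization with linearly independent simple roots $\al_i$,
simple coroots $\al_i^\vee$, fundamental weights, and an invariant form such that
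$(\al_i|\al_j)=d_ia_{ij}$ with $d_i\in\Z_{>0}$. Put
$Q^+=\bigoplus_i\Z_{\ge0}\al_i$. For $\beta=\sum_i\beta_i\al_i\in Q^+$, put
$\haut(\beta)=\sum_i\beta_i$. Elements of $I$ are also called colors.

\subsection{Definition of the algebra}
Let $\kk=\bigoplus_{n\ge0}\kk_n$ be a commutative ring with a grading. Put
$Q_{ii}=0$. For $i\ne j$, choose $Q_{ij}(u,v)=Q_{ji}(v,u)\in\kk[u,v]$. We require
it to be homogeneous of degree $-2(\al_i|\al_j)$ when $\deg u=2d_i$ and
$\deg v=2d_j$, and we require the coefficient of $u^{-a_{ij}}$ to lie in
$\kk_0^\times$.

The algebra $R(n)$ is generated by orthogonal idempotents $e(\nu)$ ($\nu\in I^n$)
with sum $1$, by $x_1,\dots,x_n$, which commute with each other and with the
$e(\nu)$, and by $\tau_1,\dots,\tau_{n-1}$. The remaining relations are
\begin{gather*}
\tau_ke(\nu)=e(s_k\nu)\tau_k,\qquad \tau_k\tau_l=\tau_l\tau_k\ \ (|k-l|>1),\qquad
\tau_k^2e(\nu)=Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})e(\nu),\\
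(\tau_kx_l-x_{s_k(l)}\tau_k)e(\nu)=\delta_{\nu_k,\nu_{k+1}}(\delta_{l,k+1}-\delta_{l,k})e(\nu),\\
(\tau_{k+1}\tau_k\tau_{k+1}-\tau_k\tau_{k+1}\tau_k)e(\nu)=\delta_{\nu_k,\nu_{k+2}}
\frac{Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})-Q_{\nu_k\nu_{k+1}}(x_{k+2},x_{k+1})}{x_k-x_{k+2}}e(\nu).
\end{gather*}
It is graded by $\deg x_ke(\nu)=2d_{\nu_k}$ and
$\deg\tau_ke(\nu)=-(\al_{\nu_k}|\al_{\nu_{k+1}})$. For $\haut(\beta)=n$, let
$R(\beta)$ be the direct factor of $R(n)$ cut out by the $e(\nu)$ with
$\sum_k\al_{\nu_k}=\beta$. We write $e(\beta,i)\in R(\beta+\al_i)$ for the sum of
the $e(\nu)$ whose last entry is $i$.

Set
$$S(\beta)=\bigotimes_{i\in I}\kk[z_{i,1},\dots,z_{i,\beta_i}]^{\Sym_{\beta_i}},
\qquad \deg z_{i,b}=2d_i .$$
This ring maps to the center of $R(\beta)$: on $e(\nu)$, substitute the $x_k$ with
$\nu_k=i$ for the variables of color $i$.

\begin{Lem}[\cite{KL09,KL11,R08}]\label{lem:std}
Let $\kk=\kk_0$ be a field.
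\begin{enumerate}[\rm(i)]
\item The grading of $R(n)$ is bounded below, and $R(n)$ is spanned by
$R(n-1)\tau_{n-1}R(n-1)$ and the subspaces $R(n-1)\kk[x_n]e(\nu)$.
\item Choose a total order on $I$. Then $R(n)$ acts faithfully on
$\bigoplus_\nu\kk[x_1,\dots,x_n]e(\nu)$, where $\tau_ke(\nu)$ acts by
$\partial_k=(x_k-x_{k+1})^{-1}(s_k-1)$, by
$s_k\circ Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})$, or by $s_k$, according as
$\nu_k=\nu_{k+1}$, $\nu_k<\nu_{k+1}$ or $\nu_k>\nu_{k+1}$.
\item This action identifies $R(m\al_i)$ with the matrix algebra
$\End_{S(m\al_i)}(\kk[x_1,\dots,x_m])$.
\end{enumerate}
\end{Lem}

\section{The cyclotomic Khovanov-Lauda-Rouquier algebras}

\subsection{Definition of the cyclotomic quotients}
Fix a dominant integral weight $\La$, and put $\ell_i=\langle\al_i^\vee,\La\rangle$.
Choose monic polynomials $a_i(u)\in\kk[u]$ of degree $\ell_i$ that are homogeneous
for $\deg u=2d_i$. The algebra $\RL(\beta)$ is the quotient of $R(\beta)$ by the
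two-sided ideal generated by the elements $a_{\nu_1}(x_1)e(\nu)$. It is understood
to be zero if $\beta\notin Q^+$.

We work with ungraded modules, and $\One_\beta$ denotes the identity functor of
$\Mod(\RL(\beta))$. The functors of the introduction are
$$\E_iN=e(\beta,i)N,\qquad \F_iM=\RL(\beta+\al_i)e(\beta,i)\otimes_{\RL(\beta)}M.$$
Their composites are given by graded bimodules, and morphisms between composites
are bimodule homomorphisms. Multiplication by the last $x_k$ and the last $\tau_k$
gives morphisms $x\in\End(\E_i)$ and $\sigma_{ij}\colon\F_j\E_i\to\E_i\F_j$.

\subsection{The two adjunctions}\label{ss:adj}
Fix $i$ and $\beta$, and put $n=\haut(\beta)$ and
$\la_i=\langle\al_i^\vee,\La-\beta\rangle$. The functors $\One_\beta$,
$\E_i\F_i\One_\beta$ and $\F_i\E_i\One_\beta$ are given by the bimodules
$$H=\RL(\beta),\quad K=e(\beta,i)\RL(\beta+\al_i)e(\beta,i),\quad
L=He(\beta-\al_i,i)\otimes_{\RL(\beta-\al_i)}e(\beta-\al_i,i)H.$$
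The adjunction $(\F_i,\E_i)$ has as unit the natural map $\eta\colon H\to K$, and
as counit the multiplication $\eps\colon L\to H$. The map
$\sigma=\sigma_{ii}\colon L\to K$ is $a\otimes b\mapsto a\tau_nb$. Let $x$ act on
$K$ by left multiplication by $x_{n+1}$, and define $x'\colon L\to L$ by
$a\otimes b\mapsto a\otimes x_nb$. The defining relations give
\begin{equation}\label{eq:slide}
x\sigma=\sigma x'+\eta\eps .
\end{equation}

\begin{Thm}[{\cite[\S\S4--5]{KK}}]\label{th:KK}
The $\kk$-module $\RL(\beta)$ is finitely generated and projective, and
$\RL(\beta+N\al_i)=0$ for $N\gg0$. The morphisms $\sigma_{ij}$ with $i\ne j$ are
isomorphisms, and so are
\begin{align*}
\rho&=(\sigma,\eta,x\eta,\dots,x^{\la_i-1}\eta)\colon L\oplus H^{\oplus\la_i}\to K
&&(\la_i\ge0),\\
\rho&=(\sigma,\eps,\eps x',\dots,\eps x'^{\,-\la_i-1})\colon L\to K\oplus H^{\oplus(-\la_i)}
&&(\la_i\le0).
\end{align*}
\end{Thm}

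Define $\heta\colon H\to L$ to be minus the $L$-component of
$\rho^{-1}x^{\la_i}\eta$ if $\la_i\ge0$, and the last entry of $\rho^{-1}$ if
$\la_i<0$. Define $\heps\colon K\to H$ to be the last entry of $\rho^{-1}$ if
$\la_i>0$, and the restriction of $\eps x'^{\,-\la_i}\rho^{-1}$ to $K$ if
$\la_i\le0$. Both maps are homogeneous.

\begin{Thm}[{\cite[Theorem~3.5]{Kas}}]\label{th:Kas}
The morphisms $\heta$ and $\heps$ are the unit and counit of an adjunction
$(\E_i,\F_i)$.
\end{Thm}

\begin{Thm}[{\cite[Proposition~3.10]{SVV}}]\label{th:SVV}
If $\kk=\kk_0$ is a field, then $\RL(\beta)$ has a symmetrizing form $t$ that is
homogeneous of degree $(\beta|\beta)-2(\La|\beta)$.
\end{Thm}

\subsection{The main results}
Call a morphism between composites of the $\E_i$ and $\F_i$ \emph{elementary} if
it is obtained, by linear combinations and by horizontal and vertical
compositions, from the following: identities, $\eta$, $\eps$, $x$, the
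$\sigma_{ij}$, the $\sigma_{ij}^{-1}$ with $i\ne j$, the entries of $\rho^{-1}$,
and the endomorphisms of the $\One_\beta$ given by $S(\beta)$. In particular,
$\heta$ and $\heps$ are elementary.

\begin{Thm}\label{th:main}
Let $i\in I$ and $\beta\in Q^+$.
\begin{enumerate}[\rm(i)]
\item The homomorphism $S(\beta)[x]\to\End(\One_\beta\E_i)$ is surjective.
\item The adjunctions $(\One_\beta\E_i,\F_i\One_\beta)$ are exactly the pairs
$\bigl((\F_ic^{-1})\circ\heta,\ \heps\circ(c\F_i)\bigr)$, where $c$ is a unit in
the image of $S(\beta)[x]$. Such an adjunction is homogeneous if and only if $c$
lies in the image of $\kk_0$.
\item Every morphism between composites of the functors $\E_j$, $\F_j$ $(j\in I)$
is elementary.
\end{enumerate}
\end{Thm}

To state the result on the center, we introduce the series
$$\Theta_\La=\sum_{\gamma_1,\gamma_2,\dots}
\frac{q^{-2(\La|\gamma_1)+\sum_c(\gamma_c|\gamma_c)}\;y^{\sum_c\gamma_c}}
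{\prod_{c\ge1}\prod_{i\in I}\prod_{r=1}^{(\gamma_c-\gamma_{c+1})_i}(1-q^{2d_ir})}.$$
The sum runs over the eventually zero sequences in $Q^+$ such that
$\gamma_c-\gamma_{c+1}\in Q^+$ for all $c$.

\begin{Thm}\label{th:center}
Let $Z^\La(\beta)$ be the center of $\RL(\beta)$.
\begin{enumerate}[\rm(i)]
\item The homomorphism $S(\beta)\to Z^\La(\beta)$ is surjective.
\item The $\kk$-module $Z^\La(\beta)$ is a direct summand of $\RL(\beta)$. For every
commutative $\kk$-algebra $\kk'$, graded or not, the center of
$\RL(\beta)\otimes_\kk\kk'$ is $Z^\La(\beta)\otimes_\kk\kk'$.
\item If $\kk=\kk_0$ is a field, then each nonzero $\RL(\beta)$ is indecomposable, and
$$\sum_{\beta\in Q^+}q^{(\beta|\beta)-2(\La|\beta)}\dim_qZ^\La(\beta)\,y^\beta
=\Theta_\La/\Theta_0 .$$
\end{enumerate}
\end{Thm}

Thus the graded dimension of the center depends neither on the field nor on the
$Q_{ij}$. In symmetric type, a ratio of this form appears in Hausel's formula for
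the Betti numbers of quiver varieties (\cite{Hau}).

For the algebra attached to a finite graph without loops, over any field,
\cite[Theorem~A(1)]{HMSW} identifies the image of $S(\beta)$ with the cohomology
ring of the quiver variety $\mathfrak M_{\La,\beta}$. This gives the following
corollary, which is the only place where we use that theorem.

\begin{Cor}
For every finite graph without loops and every field $\kk$, the map
$H^*(\mathfrak M_{\La,\beta};\kk)\to Z^\La(\beta)$ of \cite{HMSW} is a ring
isomorphism.
\end{Cor}

\section{Proof of Theorem~\ref{th:main}}

\subsection{Reduction to the center}
In this subsection we assume Theorem~\ref{th:center}(i) and deduce
Theorem~\ref{th:main}. The recursion for (i) is similar to one used by
Cautis-Lauda (\cite{CL}). The argument for (iii) is modeled on the annular
evaluation of Queffelec-Rose (\cite{QR}).

\smallskip\noindent(i)
Let $(*_\beta)$ denote the assertion for $\beta$, and write $Z=Z^\La(\beta)$. The
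two adjunctions identify $\End(\One_\beta\E_i)$ with $\Hom(H,K)$ and with
$\Hom(K,H)$. They also identify $\End(\E_i\One_\beta)$ with $\Hom(L,H)$ and with
$\Hom(H,L)$. On $e(\beta-\al_i,i)$ we have $S(\beta-\al_i)[x_n]=S(\beta)[x_n]$, and
$Z$ is the image of $S(\beta)$. Hence
\begin{align*}
(*_\beta)&\iff\Hom(H,K)=\textstyle\sum_rZx^r\eta\iff\Hom(K,H)=\sum_rZ\heps x^r,\\
(*_{\beta-\al_i})&\iff\Hom(L,H)=\textstyle\sum_rZ\eps x'^r\iff\Hom(H,L)=\sum_rZx'^r\heta .
\end{align*}

Suppose that $\la_i\ge0$ and that $(*_{\beta-\al_i})$ holds. Put
$M=\sum_rZx^r\eta$. Since $\rho$ is invertible,
$\Hom(H,K)=M+\sum_rZ\sigma x'^r\heta$. The definition of $\heta$ gives
$\sigma\heta\in M$, and \eqref{eq:slide} gives
$$\sigma x'^{r+1}\heta=x(\sigma x'^r\heta)-\eta(\eps x'^r\heta),\qquad \eps x'^r\heta\in Z.$$
So $\sigma x'^r\heta\in M$ for all $r$, and $(*_\beta)$ holds.

Suppose that $\la_i\le0$ and that $(*_\beta)$ holds. Put $M'=\sum_rZ\eps x'^r$.
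Now $\Hom(L,H)=M'+\sum_rZ\heps x^r\sigma$. We have $\heps\sigma\in M'$ by
definition, and
$\heps x^{r+1}\sigma=(\heps x^r\sigma)x'+(\heps x^r\eta)\eps$. So
$(*_{\beta-\al_i})$ holds.

The assertion $(*_{\beta+N\al_i})$ is trivial for $|N|\gg0$. Induction from the two
ends therefore proves (i).

\smallskip\noindent(ii)
Two adjunctions between the same functors differ by a unique automorphism $c$ of
the left adjoint, so the first claim follows from (i). The twisted adjunction is
homogeneous exactly when $c$ is. By (i), the ring $\End(\One_\beta\E_i)$ is
non-negatively graded, and its degree zero part is the image of $\kk_0$. A
homogeneous unit in such a ring has degree zero.

\smallskip\noindent(iii)
All the units and counits are elementary, so the adjunction bijections and their
inverses preserve elementary morphisms. It therefore suffices to treat
$\Hom(\One_\beta,X)$, where the word $X$ describes a closed path in $Q^+$. If $G$ is
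a letter with biadjoint $G^*$, then
$\Hom(\One,GY)\simeq\Hom(G^*,Y)\simeq\Hom(\One,YG)$. So we may rotate $X$.

We use induction on the length of the path, and then on the sum of the heights of
its vertices. The empty word is Theorem~\ref{th:center}(i). Otherwise, after a
rotation, $X$ contains a subword $\E_i\F_j$. By Theorem~\ref{th:KK}, this subword is
a retract, through elementary morphisms, of the sum of $\F_j\E_i$ and some identity
functors. Each word obtained by substituting one of these summands is zero, or
shorter, or has the same length and a smaller sum of heights. \qed

\subsection{Reduction to a field}
Assume Theorem~\ref{th:center}(i) over fields. We deduce (i) and (ii) over $\kk$.

Let $C$ be the cokernel of $S(\beta)\to H=\RL(\beta)$. Taking commutators with the
finitely many generators of $H$ gives a graded map $\delta\colon C\to P$, where $P$
is a finite sum of shifts of $H$. Let $\mathfrak m$ be a maximal ideal of $\kk$
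containing $\kk_{>0}$. By the assumption, $\delta\otimes\kk/\mathfrak m$ is
injective. Since $C$ is finitely generated and $P$ is projective, Nakayama's lemma
shows that $\delta_{\mathfrak m}$ is split injective.

A graded module that vanishes at all such $\mathfrak m$ is zero, because the
annihilator of a homogeneous element is a graded ideal. Apply this to
$\ker\delta$, and then to the cokernel of $\Hom(D,P)\to\Hom(D,D)$, where $D$ is the
finitely presented module $\operatorname{coker}\delta$. We find that $\delta$ is
split injective. In particular $C$ is projective, and (i) and (ii) follow.

\smallskip
\emph{From now on $\kk=\kk_0$ is a field.} Then $a_i(u)=u^{\ell_i}$. Moreover, for
$i\ne j$, the polynomial $Q_{ij}(0,v)$ is a nonzero multiple of a power of $v$.

\subsection{The cocenter}
For an algebra $B$, write $\Tr B=B/[B,B]$, and let $[b]$ be the class of $b$. The
space $\Tr R=\bigoplus_\beta\Tr R(\beta)$ is an algebra with product
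$[b]\cdot[a]=[a\otimes b]$, where $a$ occupies the first strands.

Put $\widehat\Gamma^m=\kk[x_1^{\pm1},\dots,x_m^{\pm1}]^{\Sym_m}$ and
$\widehat\Gamma=\bigoplus_{m\ge0}\widehat\Gamma^m$. We give $\widehat\Gamma$ the
product $(gh)(x)=\sum g(x_U)h(x_V)$, where the sum runs over the decompositions of
the set of variables into two subsets $U,V$ of the appropriate sizes. The
coproduct regards $h$ as a function of two groups of variables.

For a finitely supported sequence $\bn=(n_r)_{r\in\Z}$ of non-negative integers,
let $x^{(\bn)}\in\widehat\Gamma^{|\bn|}$ be the monomial symmetric function in which
the exponent $r$ occurs $n_r$ times. These elements form a basis, and
$$x^{(\bn)}x^{(\bn')}=\binom{\bn+\bn'}{\bn}x^{(\bn+\bn')},\qquad
\Delta x^{(\bn)}=\sum_{\bn'+\bn''=\bn}x^{(\bn')}\otimes x^{(\bn'')}.$$
Thus $\widehat\Gamma$ is the divided power bialgebra on $\kk[x^{\pm1}]$. The
polynomials form a sub-bialgebra $\Gamma=\bigoplus_m\Gamma^m$, and we put
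$\Gamma^+=\bigoplus_{m\ge1}\Gamma^m$.

Take a copy $\Gamma_i\subset\widehat\Gamma_i$ for each color $i$. Give
$\widehat\Gamma_i^m$ the weight $m\al_i$, and give its variables the degree $2d_i$.
Let $\cA\subset\hA$ be the free products of the algebras $\Gamma_i$ and of the
algebras $\widehat\Gamma_i$. They are cocommutative bialgebras, graded by weight and
by degree. A subscript $\beta$ refers to the weight. Define
$$f_{i,+}^{(m)}(u)=\prod_{a=1}^m(u-x_a)^{-1}\in\Gamma_i^m[[u^{-1}]].$$

By Lemma~\ref{lem:std}(iii), the matrix trace is an isomorphism
$\tr\colon\Tr R(m\al_i)\to\Gamma_i^m$. An operator $\sum_{w\in\Sym_m}c_ww$ with
rational coefficients $c_w$ has trace $\sum_ww(c_1)$. It follows that $\tr$ is
multiplicative, so its inverses define a graded algebra homomorphism
$$\pi\colon\cA\to\Tr R .$$

For $\partial_{m-1}\cdots\partial_1$ we have $c_1=\prod_a(x_{a+1}-x_a)^{-1}$. By
partial fractions and induction on $m$, the sum of $w(c_1)$ over the $w$ fixing $m$
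is $\prod_{a<m}(x_m-x_a)^{-1}$. Reversing the order of the variables multiplies
$c_1$ by $(-1)^{m-1}$. Hence
\begin{equation}\label{eq:tr}
\tr\Bigl(\frac1{u-x_m}\,\tau_{m-1}\cdots\tau_1\Bigr)=f_{i,+}^{(m)}(u)
=(-1)^{m-1}\tr\Bigl(\tau_{m-1}\cdots\tau_1\,\frac1{u-x_1}\Bigr).
\end{equation}

The next lemma is a variant of a spanning result in \cite[\S3]{HS}.

\begin{Lem}\label{lem:span}
The homomorphism $\pi$ is surjective.
\end{Lem}

\begin{proof}
We treat $\Tr R(n)$ by induction on $n$. For $1\le p\le n$, let $X_p$ be the span of
the classes $[ag\tau_p\cdots\tau_{n-1}]$. Here $a\in R(p)$, and $g$ is a polynomial in
$x_{p+1},\dots,x_n$ times an idempotent that prescribes the last $n-p$ colors. Then
$X_n=\Tr R(n)$. We apply Lemma~\ref{lem:std}(i) to $a$.

If $a=a'\tau_{p-1}a''$ with $a',a''\in R(p-1)$, then the class equals
$[a''a'g\tau_{p-1}\cdots\tau_{n-1}]$, which lies in $X_{p-1}$. In the other case the
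class has the form $[g'e(\mu)\tau_1\cdots\tau_{n-p}]\cdot[a']$, with $g'$ a polynomial
and $a'\in R(p-1)$. The first factor vanishes unless $\mu$ is constant, so both
factors lie in the image of $\pi$. Only the second case occurs for $p=1$.
\end{proof}

Let $i\ne j$. For $h\in\widehat\Gamma_j^l$, write
$$h^{[u]}=h(x_1,\dots,x_l)\prod_{b=1}^lQ_{ij}(u,x_b)\in\widehat\Gamma_j^l[u].$$
The color $i$ will be clear from the context. The map $h\mapsto h^{[u]}$ respects
the product and the coproduct.

The \emph{polar coefficients} of a series in $u$ are the coefficients of the
negative powers of $u$. Let $\cI\subset\cA$ be the two-sided ideal generated by the
polar coefficients of
\begin{equation}\label{eq:rel}
\sum_{p=0}^m(-1)^pf_{i,+}^{(m-p)}(u)\;h^{[u]}\;f_{i,+}^{(p)}(u)
\qquad(i\ne j,\ \ m,l\ge1,\ \ h\in\Gamma_j^l).
\end{equation}
Let $\cJ\subset\cA$ be the left ideal generated by the polar coefficients of
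$u^{\ell_i}f_{i,+}^{(m)}(u)$, for $i\in I$ and $m\ge1$.

\begin{Lem}\label{lem:rel}
The surjection $\cA_\beta\to\Tr\RL(\beta)$ induced by $\pi$ vanishes on
$(\cI+\cJ)_\beta$.
\end{Lem}

\begin{proof}
By \eqref{eq:tr}, the generators of $\cJ$ are sent to the classes
$\pm[\tau_{m-1}\cdots\tau_1x_1^{\ell_i+r}e(i^m)]$ with $r\ge0$. Left multiplication in
$\Tr R$ adds strands after these, so it preserves the image of the cyclotomic
ideal. This settles $\cJ$.

For $\cI$, use Lemma~\ref{lem:std}(ii) with $i<j$. For $0\le p\le m$ put
$e_p=e(i^p,j^l,i^{m-p})$. On $e_p$, call the variables of color $i$ $x_1,\dots,x_m$
and those of color $j$ $y_1,\dots,y_l$, in their order of appearance. This
identifies the corresponding summand $P_p$ of the polynomial representation with
$\kk[x,y]$. The following operators come from $R(m\al_i+l\al_j)$:
\begin{itemize}
\item the divided difference in $x_a,x_{a+1}$, written $\partial_a$, on $P_p$ for $a\ne p$;
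\item an operator $\tilde h\in R(l\al_j)$ of trace $h$, acting on the $y_b$ in any $P_p$;
\item the identity map $P_{p-1}\to P_p$;
\item multiplication by $\prod_bQ_{ij}(x_p,y_b)$, as a map $P_p\to P_{p-1}$.
\end{itemize}
The last two move the $p$-th strand of color $i$ across the strands of color $j$.

Fix $r\ge0$, and put $g(u)=u^r\prod_bQ_{ij}(u,y_b)$. For $1\le p\le m$, the operator
$$T_p=\tilde h\,\partial_{m-1}\cdots\partial_p\;g(x_p)\;\partial_{p-1}\cdots\partial_1
\colon P_p\to P_{p-1}$$
comes from the algebra. Composing it with the identity map $P_{p-1}\to P_p$ in the
two possible orders gives elements supported on $e_p$ and on $e_{p-1}$. Their classes
$[T_p]_p$ and $[T_p]_{p-1}$ are equal.

Let $\Res_u$ denote the coefficient of $u^{-1}$, and put
$Y_p=\pi\bigl(\Res_uu^rf_{i,+}^{(m-p)}(u)h^{[u]}f_{i,+}^{(p)}(u)\bigr)$. We have
$$\partial_p\circ g(x_p)-g(x_{p+1})\circ\partial_p=-\Res_u\frac{g(u)}{(u-x_p)(u-x_{p+1})}.$$
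Together with \eqref{eq:tr}, this gives
$$[T_p]_p-[T_{p+1}]_p=(-1)^{m-p}Y_p\quad(0<p<m),\qquad
[T_1]_0=(-1)^{m-1}Y_0,\qquad[T_m]_m=Y_m .$$
The sum of the first equalities telescopes to $[T_1]_0-[T_m]_m$. Hence
$\sum_p(-1)^pY_p=0$.
\end{proof}

\subsection{Residues}\label{ss:res}
Let $\widehat S(\beta)$ be defined like $S(\beta)$, but with Laurent polynomials. Put
$$\zeta_{ii}(u,v)=(u-v)^2,\qquad\zeta_{ij}(u,v)=Q_{ij}(u,v)^{-1}\quad(i\ne j).$$
Then $\zeta_{ij}(u,v)=\zeta_{ji}(v,u)$, and $\zeta_{ij}(u,v)$ is a unit in
$\kk[v^{\pm1}][[u]]$.

For a symmetric Laurent series $g$ in $x_1,\dots,x_m$, let $\oint_mg$ be the
coefficient of $(x_1\cdots x_m)^{-1}$ in
$g\,x_2x_3^2\cdots x_m^{m-1}\prod_{a<b}(x_b-x_a)$. In characteristic $0$ this equals
$1/m!$ times the residue of $g\prod_{a<b}(x_a-x_b)^2$. Therefore, if $g$ is symmetric
in two groups $x$ and $x'$ of $m$ and $m'$ variables, then
\begin{equation}\label{eq:fub}
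\oint_{m+m'}\ \sum_{w\in\Sym_{m+m'}/\Sym_m\times\Sym_{m'}}w(g)
=\oint_m\oint_{m'}g\prod_{a,b}(x_a-x'_b)^2 .
\end{equation}
Both sides are defined over $\Z$, so \eqref{eq:fub} holds in every characteristic.

For $h\in\widehat\Gamma_i^m$ and $s\in\widehat S(\beta)$, define
$h\cdot s\in\widehat S(\beta-m\al_i)$ by
\begin{equation}\label{eq:act}
(h\cdot s)(z)=\oint_mh(x)\,s(x,z)\prod_{a=1}^m\prod_{j,b}\zeta_{ij}(x_a,z_{j,b}).
\end{equation}
The $x_a$ replace $m$ of the variables of color $i$, and each $\zeta_{ij}$ is
expanded in powers of $x_a$. If $m>\beta_i$, we put $h\cdot s=0$. By \eqref{eq:fub},
this makes $\bigoplus_\beta\widehat S(\beta)$ into an $\hA$-module. It is a level one
lattice vertex operator representation.

For $s\in\widehat S(\beta)$, define a linear form $\Phi_s$ on $\hA$, supported on
$\hA_\beta$, by
$$\Phi_s(a)=a\cdot s\in\widehat S(0)=\kk .$$
We say that a linear form has degree $d$ if it is supported in degree $-d$. Counting
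degrees in \eqref{eq:act} gives
\begin{equation}\label{eq:deg}
\deg\Phi_s=\deg s+(\beta|\beta).
\end{equation}
Put $z^\La=\prod_{i,b}z_{i,b}^{\ell_i}\in S(\beta)$. It has degree $2(\La|\beta)$.

\begin{Prop}\label{prop:key}
Every homogeneous linear form on $\cA_\beta$ that vanishes on $(\cI+\cJ)_\beta$ is
the restriction of $\Phi_{s/z^\La}$ for some $s\in S(\beta)$.
\end{Prop}

This is proved in \S\ref{sec:proof}.

\subsection{The center}
We deduce Theorem~\ref{th:center}(i) from Proposition~\ref{prop:key}. We may assume
that $\RL(\beta)\ne0$. By Lemma~\ref{lem:rel} and the proposition,
$t\circ\pi=\Phi_{c/z^\La}|_\cA$ for some homogeneous $c\in S(\beta)$. By
Theorem~\ref{th:SVV} and \eqref{eq:deg}, $c$ has degree $0$. It is nonzero by
Lemma~\ref{lem:span}, so $c\in\kk^\times$.

Consider a word $h_p\cdots h_1$ of weight $\beta$, with $h_a\in\Gamma_{i_a}^{m_a}$,
and an element $s\in S(\beta)$. Multiplying the polynomial
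$h_1\otimes\dots\otimes h_p$ by $s$ gives a sum of words, and $\pi$ sends this sum to
$s\,\pi(h_p\cdots h_1)$. By \eqref{eq:act}, the value of $\Phi_{1/z^\La}$ on this sum is
$\Phi_{s/z^\La}(h_p\cdots h_1)$. Hence
\begin{equation}\label{eq:t}
t(s\,\pi(a))=c\,\Phi_{s/z^\La}(a)\qquad(a\in\cA_\beta,\ s\in S(\beta)).
\end{equation}

Let $\xi\in Z^\La(\beta)$ be homogeneous. Then $b\mapsto t(\xi b)$ is a homogeneous
trace on $\RL(\beta)$. By Lemmas~\ref{lem:span} and \ref{lem:rel},
Proposition~\ref{prop:key} and \eqref{eq:t}, it equals $b\mapsto t(sb)$ for some
$s\in S(\beta)$. Since $t$ is non-degenerate, $\xi$ is the image of $s$. This proves
Theorem~\ref{th:center}(i).

The center is therefore a finite-dimensional non-negatively graded algebra whose
degree zero part is $\kk$. It is local, so $\RL(\beta)$ is indecomposable.

We also obtain a presentation of the cocenter.

\begin{Cor}\label{cor:pres}
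The map $\pi$ induces an isomorphism
$\cA_\beta/(\cI+\cJ)_\beta\simeq\Tr\RL(\beta)$.
\end{Cor}

\begin{proof}
By Proposition~\ref{prop:key}, it suffices to show that each $\Phi_{s/z^\La}|_\cA$
comes from a trace on $\RL(\beta)$. Choose $\La'$ with $\La'-\La$ dominant and
$R^{\La'}(\beta)\ne0$. This is possible because the grading of $R(\beta)$ is bounded
below. Let $t'$ be the symmetrizing form of $R^{\La'}(\beta)$. By \eqref{eq:t} for
$\La'$, our form is proportional to $a\mapsto t'(sz^{\La'-\La}\pi(a))$. The central
element $z^{\La'-\La}$ multiplies the cyclotomic ideal for $\La$ into the one for
$\La'$, and the claim follows.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:proof}

\subsection{Correlation functions}
The dual $\hA^*$ is a commutative algebra. It is a left $\hA$-module by
$(a\Phi)(b)=\Phi(ba)$. If $\Delta a=\sum a'\otimes a''$, then
$a(\Phi\Psi)=\sum(a'\Phi)(a''\Psi)$. We also have $a\Phi_s=\Phi_{a\cdot s}$.

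Let $\cV\subset\hA^*$ be the subalgebra generated by all the $\Phi_s$. It is an
$\hA$-submodule, graded by weight and by degree, and $\cV_0=\kk$. For each
$\Phi\in\cV$ there is an integer $N$ such that
\begin{equation}\label{eq:smooth}
x^{(\bn)}\Phi=0\quad\text{whenever $n_r>0$ for some $r\ge N$},
\end{equation}
in every color. For $\Phi_s$ this follows from \eqref{eq:act}, and it passes to
products.

Put $\delta(u)=(u^{-r-1})_{r\in\Z}$. In color $i$, define
$$f_i^{(m)}(u)=\sum_{|\bn|=m}x^{(\bn)}\,\delta(u)^{\bn}
=\prod_{a=1}^m\Bigl(\sum_{r\in\Z}x_a^ru^{-r-1}\Bigr).$$
The part of this sum with $\bn$ supported on $r\ge0$ is $f_{i,+}^{(m)}(u)$. Let
$f_{i,-}^{(m)}(u)$ be the part with $\bn$ supported on $r<0$. It is a power series in
$u$. By \eqref{eq:smooth}, $f_i^{(m)}(u)$ maps $\cV$ to $\cV((u))$, and
$f_{i,+}^{(m)}(u)$ maps $\cV$ to $\cV[u^{-1}]$.

Let $w$ be a formal variable, and put $U=\sum_mw^mf_i^{(m)}(u)$ and
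$U_\pm=\sum_mw^mf_{i,\pm}^{(m)}(u)$. Then
\begin{equation}\label{eq:U}
U=U_-U_+,\qquad U_\pm^{-1}=U_\pm|_{w\mapsto-w},\qquad U(\Phi\Psi)=(U\Phi)(U\Psi).
\end{equation}
In \eqref{eq:act}, the series $f_i^{(m)}(u)$ sets every $x_a$ equal to $u$. The factor
$\prod_{a<b}(x_b-x_a)$ in $\oint_m$ then vanishes for $m\ge2$. Hence
\begin{equation}\label{eq:vertex}
f_i^{(1)}(u)\cdot s=s(u,z)\prod_{j,b}\zeta_{ij}(u,z_{j,b}),\qquad
f_i^{(m)}(u)\cdot s=0\quad(m\ge2).
\end{equation}

\begin{Lem}\label{lem:comm}
Let $i\ne j$ and $h\in\widehat\Gamma_j^l$. Then
$f_i^{(m)}(u)h^{[u]}=h^{[u]}f_i^{(m)}(u)$ on $\cV$. Moreover, $\cI\cV=0$.
\end{Lem}

\begin{proof}
For $\Phi_s$, only $m=1$ needs to be checked. Compute the two products by
\eqref{eq:act} and \eqref{eq:vertex}. The integrands differ only in the way
$\prod_bQ_{ij}(u,x_b)^{-1}$ is expanded, and this factor is cancelled in $h^{[u]}$.
The relation passes to products in $\cV$ by \eqref{eq:U}, because $h\mapsto h^{[u]}$
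respects the coproduct.

Now apply the relation to $U_+^{-1}\Phi$, which is a Laurent polynomial in $u$. We get
$$U_+h^{[u]}U_+^{-1}\Phi=U_-^{-1}h^{[u]}U_-\Phi .$$
The right-hand side has no negative powers of $u$. The coefficient of $w^m$ on the
left is \eqref{eq:rel} applied to $\Phi$.
\end{proof}

\subsection{Restriction to diagonals}
A \emph{type} of weight $\beta$ is a sequence $\om=((i_1,m_1),\dots,(i_p,m_p))$ with
all $m_a\ge1$ and $\sum_am_a\al_{i_a}=\beta$. Put
$$\|\om\|=\sum_am_a^2,\qquad \gamma_c(\om)=\sum_{a:\,m_a\ge c}\al_{i_a},\qquad
D_\om=\prod_{a<b}\zeta_{i_ai_b}(u_a,u_b)^{\min(m_a,m_b)} .$$
Let $\Sym_\om$ be the group of permutations of the entries that fix $\om$. For
$\Phi\in\cV_\beta$, define
$$\Phi[\om]=\bigl(f_{i_p}^{(m_p)}(u_p)\cdots f_{i_1}^{(m_1)}(u_1)\Phi\bigr)(1)
\in\kk((u_p))\cdots((u_1)).$$

Suppose that $\Phi=\Phi_{s_1}\cdots\Phi_{s_N}$ with $s_c\in\widehat S(\gamma_c)$. Then
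\eqref{eq:U} and \eqref{eq:vertex} give
\begin{equation}\label{eq:prod}
\Phi[\om]=\sum_{B_1,\dots,B_N}\ \prod_{c=1}^N\Bigl(s_c\bigl((u_a)_{a\in B_c}\bigr)
\prod_{a<b\text{ in }B_c}\zeta_{i_ai_b}(u_a,u_b)\Bigr).
\end{equation}
The sum runs over the subsets $B_c\subset\{1,\dots,p\}$ such that
$\sum_{a\in B_c}\al_{i_a}=\gamma_c$ and each $a$ lies in exactly $m_a$ of them.

It follows that for every $\Phi\in\cV_\beta$ the series $\Phi[\om]$ is a rational
function. It is unchanged when the entries of $\om$ and the variables are permuted
simultaneously. Two indices $a,b$ lie together in at most $\min(m_a,m_b)$ of the sets
$B_c$, so
\begin{equation}\label{eq:poles}
\Phi[\om]\prod_{a<b,\ i_a\ne i_b}Q_{i_ai_b}(u_a,u_b)^{\min(m_a,m_b)}
\in\kk[u_1^{\pm1},\dots,u_p^{\pm1}].
\end{equation}

\begin{Lem}\label{lem:lead}
Let $\Phi\in\cV_\beta$.
\begin{enumerate}[\rm(i)]
\item If $\Phi[\om]=0$ for all $\om$, then $\Phi=0$.
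\item If $\Phi[\om']=0$ whenever $\|\om'\|>\|\om\|$, then $\Phi[\om]=gD_\om$ for an
$\Sym_\om$-invariant Laurent polynomial $g$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that $\Phi$ is homogeneous. Fix a color $i$, an integer $m\ge1$ and a
homogeneous linear form $\mu$ on $\cV$. In color $i$, put
$$G(\xi)=\sum_{|\bn|=m}\mu(x^{(\bn)}\Phi)\,\xi^{\bn},\qquad\xi=(\xi_r)_{r\in\Z}.$$
By \eqref{eq:smooth} and homogeneity, $G$ is a polynomial. The multiplication rule for
the $x^{(\bn)}$ gives
\begin{equation}\label{eq:G}
G\Bigl(\sum_{a=1}^kt_a\delta(u_a)\Bigr)=\sum_{n_1+\dots+n_k=m}t_1^{n_1}\cdots t_k^{n_k}\,
\mu\bigl(f_i^{(n_k)}(u_k)\cdots f_i^{(n_1)}(u_1)\Phi\bigr).
\end{equation}

(i) We use induction on $\haut(\beta)$, the case $\beta=0$ being clear. The inductive
hypothesis gives $f_i^{(n)}(u)\Phi=0$ for all $i$ and all $n\ge1$. So \eqref{eq:G}
vanishes. If $G$ involves only $k$ consecutive variables $\xi_r$, the substitution in
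\eqref{eq:G} is invertible over $\kk(u_1,\dots,u_k)$, by the Vandermonde determinant.
Hence $G=0$. Taking for $\mu$ the evaluations at homogeneous elements of $\hA$, we see
that $\Phi$ vanishes on every nonempty word.

(ii) By \eqref{eq:poles} and the symmetry, it suffices to prove the following. If
$i_1=i_2=i$ and $m_1\ge m_2=l$, then the Laurent polynomial \eqref{eq:poles} is
divisible by $d^{2l}$, where $d=u_2-u_1$.

Let $m=m_1+m_2$, and let $\mu$ be any coefficient of
$\Psi\mapsto(f_{i_p}^{(m_p)}(u_p)\cdots f_{i_3}^{(m_3)}(u_3)\Psi)(1)$. Put
$O=\kk[u_1^{\pm1},u_2^{\pm1}]$, and write
$$G\bigl(t_1\delta(u_1)+t_2\delta(u_2)\bigr)=\sum_nG_nt_1^{m-n}t_2^n,\qquad G_n\in O.$$
By \eqref{eq:G}, $G_l$ is the corresponding coefficient of $\Phi[\om]$. By the
hypothesis, $G_n=0$ unless $l\le n\le m-l$.

The entries of $\delta'=(\delta(u_2)-\delta(u_1))/d$ lie in $O$. Therefore
$$G\bigl(y\delta(u_1)+w\delta'\bigr)=\sum_{n=l}^{m-l}G_n\,(y-w/d)^{m-n}(w/d)^n$$
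lies in $O[y,w]$. It is divisible by $w^l(w-dy)^l$ over $O[d^{-1}]$, and hence over
$O$, because this divisor is monic in $w$. So its coefficient of $w^ly^{m-l}$ lies in
$d^lO$. That coefficient is $G_l/d^l$, and thus $G_l\in d^{2l}O$.

We have shown that each coefficient of $\Phi[\om]$ in $u_3,\dots,u_p$ lies in
$d^{2l}O$. This remains true after multiplication by a polynomial, which proves the
claim.
\end{proof}

Let $\bp=(p_i)_{i\in I}$ with $p_i\in\Z_{\ge0}\cup\{\infty\}$. Define $\cV(\bp)$ to be
the space of $\Phi\in\cV$ such that
\begin{equation}\label{eq:bound}
u^{p_i}f_i^{(m)}(u)\Phi\in\cV[[u]]\qquad\text{for all $m\ge1$ and all $i$ with $p_i<\infty$.}
\end{equation}
By \eqref{eq:U}, we get the same space if $f_i^{(m)}$ is replaced by $f_{i,+}^{(m)}$. In
particular, $\cV(\boldsymbol\ell)$ is the subspace killed by $\cJ$, where
$\boldsymbol\ell=(\ell_i)_i$. For $J\subset I$, the subspace $\cV^J$ killed by all the
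$\Gamma_j^+$ with $j\in J$ is $\cV(\bp)$, with $p_j=0$ on $J$ and $p_j=\infty$
elsewhere.

Call a product $\Phi_{s_1}\cdots\Phi_{s_N}$ \emph{$\bp$-admissible} if $s_2,\dots,s_N$
are polynomials and $s_1$ has a pole of order at most $p_i$ in each variable of color
$i$. By \eqref{eq:U} and \eqref{eq:vertex}, such a product lies in $\cV(\bp)$.

\begin{Lem}\label{lem:lift}
Let $g$ be an $\Sym_\om$-invariant Laurent polynomial with a pole of order at most
$p_{i_a}$ in each $u_a$. Then there is a linear combination $\Pi$ of $\bp$-admissible
products such that $\Pi[\om]=gD_\om$, and such that $\Pi[\om']=0$ whenever
$\|\om'\|\ge\|\om\|$ and $\om'$ is not a rearrangement of $\om$. If $g$ is homogeneous,
$\Pi$ can be chosen of degree $\deg g+\sum_c(\gamma_c(\om)|\gamma_c(\om))$.
\end{Lem}

\begin{proof}
Take $\Pi=\prod_c\Phi_{s_c}$ with $s_c\in\widehat S(\gamma_c(\om))$. If $(B_c)$ indexes
a term of \eqref{eq:prod} for a type $\om'$, then
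$$\|\om'\|=\sum_{c,c'}|B_c\cap B_{c'}|\le\sum_{c,c'}\min(|B_c|,|B_{c'}|)=\|\om\|.$$
Equality holds only if $B_1\supset B_2\supset\cdots$. In that case $\om'$ is a
rearrangement of $\om$, and the sets $B_c$ are uniquely determined. Thus
$$\Pi[\om]=D_\om\prod_cs_c\bigl((u_a)_{m_a\ge c}\bigr).$$

For polynomial $s_c$, the products $\prod_cs_c$ span a ring. This ring contains the
coefficients of $\prod_{i_a=i,\,m_a\ge c}(T-u_a)$ for all $i$ and $c$. By division, it
contains those of $\prod_{i_a=i,\,m_a=c}(T-u_a)$. So it is the ring of all
$\Sym_\om$-invariant polynomials. The poles of $g$ can be placed in $s_1$, which
involves every $u_a$. The degree is given by \eqref{eq:deg}.
\end{proof}

\begin{Prop}\label{prop:gen}
The space $\cV(\bp)$ is spanned by the $\bp$-admissible products.
\end{Prop}

\begin{proof}
Let $0\ne\Phi\in\cV(\bp)_\beta$. Choose $\om$ with $\Phi[\om]\ne0$ and $\|\om\|$
maximal, and write $\Phi[\om]=gD_\om$ by Lemma~\ref{lem:lead}. The function $D_\om$ is
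a unit in the ring of power series in $u_1$ over $\kk((u_p))\cdots((u_2))$. So
\eqref{eq:bound} shows that $g$ has a pole of order at most $p_{i_1}$ in $u_1$.
Permuting the entries of $\om$, we get the corresponding bound in every $u_a$.

Now subtract the element $\Pi$ of Lemma~\ref{lem:lift}. Doing this for each type of
maximal norm, up to rearrangement, lowers the maximal norm. By
Lemma~\ref{lem:lead}(i), the process ends with $0$.
\end{proof}

\subsection{Separation of poles}
For $i\ne j$, let $\mathcal P_{ij}\subset\cA$ be the set of polar coefficients of the
series $f_{i,+}^{(m)}(u)h^{[u]}$, where $m,l\ge1$ and $h\in\Gamma_j^l$. This series is
the term $p=0$ of \eqref{eq:rel}. Hence
\begin{equation}\label{eq:P}
\mathcal P_{ij}\subset\cA\Gamma_j^+\cap(\cA\Gamma_i^++\cI).
\end{equation}

\begin{Lem}\label{lem:split}
Let $J\subset I$ and $i\notin J$. If $\Psi\in\cV_\beta$ is killed by $\mathcal P_{ij}$
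and $\mathcal P_{ji}$ for all $j\in J$, then $\Psi\in\cV^{\{i\}}+\cV^J$.
\end{Lem}

\begin{proof}
Let $j\in J$ and $m,l\ge1$. We first show that
\begin{equation}\label{eq:double}
Q_{ij}(u,v)^lf_i^{(m)}(u)f_j^{(l)}(v)\Psi\quad
\text{has no term $u^av^b$ with $a<0$ and $b<0$.}
\end{equation}
Since $f_j^{(l)}(v)$ is a product of delta functions,
$Q_{ij}(u,v)^lf_j^{(l)}(v)=f_j^{(l)}(v)^{[u]}$. By \eqref{eq:U} and
Lemma~\ref{lem:comm}, the series in \eqref{eq:double} therefore equals
$$\sum_{k=0}^lf_{j,-}^{(l-k)}(v)^{[u]}\;f_i^{(m)}(u)\;f_{j,+}^{(k)}(v)^{[u]}\,\Psi .$$
The term $k=0$ has no negative powers of $v$. For $k\ge1$, write
$f_i^{(m)}=\sum_nf_{i,-}^{(m-n)}f_{i,+}^{(n)}$. Since $\mathcal P_{ij}\Psi=0$, this term
has no negative powers of $u$. This proves \eqref{eq:double}. It also holds with $i$
and $j$ exchanged.

Now choose $\om$ with $\Psi[\om]\ne0$ and $\|\om\|$ maximal, and write
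$\Psi[\om]=gD_\om$. Take two entries of $\om$, one of color $i$ and one with color in
$J$. Rearrange $\om$ so that they are the first two entries and $m_1\le m_2$. Put
$\mathbb F=\kk((u_p))\cdots((u_3))$. Then $Q_{i_1i_2}(u_1,u_2)^{m_1}D_\om$ is a unit in
$\mathbb F[[u_1,u_2]]$. By \eqref{eq:double}, its product with $g$ lies in
$$\mathbb F[[u_1,u_2]][u_1^{-1}]+\mathbb F[[u_1,u_2]][u_2^{-1}].$$
This space is an $\mathbb F[[u_1,u_2]]$-module, so it contains $g$. Thus no monomial of
$g$ has negative exponents in both $u_1$ and $u_2$.

It follows that each monomial of $g$ has no negative exponent in color $i$, or has no
negative exponent in the colors of $J$. So $g=g'+g''$, where $g'$ and $g''$ are
$\Sym_\om$-invariant, $g'$ has no poles in color $i$, and $g''$ has no poles in the
colors of $J$. Lemma~\ref{lem:lift} lifts $g'$ to $\cV^{\{i\}}$ and $g''$ to $\cV^J$.
By \eqref{eq:P} and $\cI\cV=0$, both lifts satisfy the hypothesis on $\Psi$. We subtract
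them and conclude as in Proposition~\ref{prop:gen}.
\end{proof}

\subsection{Extension of linear forms}
Let $\mathcal N$ be the span of the linear forms on $\cA/\cI$ that are homogeneous for
weight and degree. It is a left $\cA$-module by $(a\phi)(b)=\phi(ba)$, and it is killed
by $\cI$.

\begin{Prop}\label{prop:ext}
There is an $\cA$-linear map $\iota\colon\mathcal N\to\cV$ that preserves weight and
degree and satisfies $\iota(\phi)|_\cA=\phi$ for all $\phi$.
\end{Prop}

\begin{proof}
Let $\iota$ be the identity on $\mathcal N_0=\kk=\cV_0$. Suppose that $\iota$ has been
defined, and is $\cA$-linear, in heights less than $\haut(\beta)$. Let $\phi$ run over a
homogeneous basis of $\mathcal N_\beta$. For $J\subset I$, call $\Phi\in\cV_\beta$ a
\emph{$J$-solution} if
$$h\Phi=\iota(h\phi)\qquad\text{for all $j\in J$ and $h\in\Gamma_j^+$.}$$
We shall construct an $I$-solution. Its component of degree $\deg\phi$ is again an
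$I$-solution, and we take this component as $\iota(\phi)$.

\smallskip
\emph{One color.} Fix $i$. For $r\ge0$, put $\theta_r=\Phi_{z^{-r-1}}\in\cV_{\al_i}$.
In this paragraph all multi-indices are supported on $r\ge0$ and refer to the color
$i$. By \eqref{eq:act} and the coproduct formula,
$x^{(\bn')}\theta^\bn=\binom{\bn}{\bn'}\theta^{\bn-\bn'}$. Put
$$\Phi^i=-\sum_{\bn\ne0}(-\theta)^\bn\,\iota(x^{(\bn)}\phi).$$
This sum is finite, because $\cA$ is non-negatively graded and $\phi$ is homogeneous.
For $\bq\ne0$ we compute
\begin{align*}
\iota(x^{(\bq)}\phi)-x^{(\bq)}\Phi^i
&=\sum_{\bn}\sum_{\bq'+\bq''=\bq}(-1)^{|\bn|}\binom{\bn}{\bq'}\theta^{\bn-\bq'}
\iota\bigl(x^{(\bq'')}x^{(\bn)}\phi\bigr)\\
&=\sum_{\bn'}(-\theta)^{\bn'}\,
\iota\Bigl(\sum_{\bq'+\bq''=\bq}(-1)^{|\bq'|}x^{(\bq'')}x^{(\bq')}x^{(\bn')}\phi\Bigr)=0 .
\end{align*}
Here we substituted $\bn=\bq'+\bn'$ and used
$\sum_{\bq'}(-1)^{|\bq'|}\binom{\bq}{\bq'}=0$. Thus $\Phi^i$ is an $\{i\}$-solution.

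\smallskip
\emph{Adding a color.} Let $\Phi^J$ be a $J$-solution, and let $i\notin J$. Then
$a\Phi^J=\iota(a\phi)$ for all $a\in\cA\Gamma_j^++\cI$ with $j\in J$. Similarly,
$a\Phi^i=\iota(a\phi)$ for all $a\in\cA\Gamma_i^++\cI$. By \eqref{eq:P}, the difference
$\Phi^J-\Phi^i$ is killed by $\mathcal P_{ij}$ and $\mathcal P_{ji}$ for all $j\in J$.
Lemma~\ref{lem:split} gives $\Phi^J-\Phi^i=\Psi'+\Psi''$ with
$\Psi'\in\cV_\beta^{\{i\}}$ and $\Psi''\in\cV_\beta^J$. Then
$$\Phi^J-\Psi''=\Phi^i+\Psi'$$
is a $(J\cup\{i\})$-solution. By induction we obtain an $I$-solution.

\smallskip
Finally, for $a\in\cA_\beta$ and $\phi\in\mathcal N_\beta$ we have
$\iota(\phi)(a)=a\,\iota(\phi)=\iota(a\phi)=\phi(a)$ in $\cV_0=\kk$.
\end{proof}

\subsection{End of the proof}
Let $\phi$ be as in Proposition~\ref{prop:key}. Then $\phi\in\mathcal N$ and
$\cJ\phi=0$, so $\iota(\phi)\in\cV(\boldsymbol\ell)$. By Proposition~\ref{prop:gen},
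$\iota(\phi)$ is a sum of products $\Phi_{s_1/z^\La}\Phi_{s_2}\cdots\Phi_{s_N}$ in which
all the $s_c$ are polynomials.

Restriction from $\cV$ to $\cA^*$ is an algebra homomorphism, since $\cA$ is a
sub-bialgebra of $\hA$. By \eqref{eq:act}, it kills $\Phi_s$ whenever $s$ is a
polynomial of nonzero weight. Hence $\phi=\iota(\phi)|_\cA$ is the restriction of
$\Phi_{s/z^\La}$ for some $s\in S(\beta)$. \qed

\subsection{The graded dimension}
It remains to prove the formula in Theorem~\ref{th:center}(iii).

Filter $\cV(\boldsymbol\ell)_\beta$ by the largest $\|\om\|$ such that
$\Phi[\om]\ne0$. By Lemmas~\ref{lem:lead} and \ref{lem:lift} and the proof of
Proposition~\ref{prop:gen}, the associated graded space is
$$\bigoplus_\om\ \Bigl(\prod_au_a^{-\ell_{i_a}}\Bigr)\,\kk[u_1,\dots,u_p]^{\Sym_\om}.$$
Here $\om$ runs over the types of weight $\beta$ up to rearrangement, and the degrees in
the summand $\om$ are raised by $\sum_c(\gamma_c(\om)|\gamma_c(\om))$. These classes of
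types correspond bijectively to the sequences $(\gamma_c)$ in the definition of
$\Theta_\La$. So $\cV(\boldsymbol\ell)$ has character $\Theta_\La$. In the same way,
$\cV(\mathbf0)=\cV^I$ has character $\Theta_0$.

Let $\mathcal T=\bigoplus_\beta(\Tr\RL(\beta))^*\subset\mathcal N$. We claim that
$$\cV^I\otimes\mathcal T\to\cV(\boldsymbol\ell),\qquad
\Psi\otimes\phi\mapsto\Psi\,\iota(\phi)$$
is bijective. For $a\in\cA$ we have $a(\Psi\,\iota(\phi))=\Psi\,\iota(a\phi)$. Suppose
that the weight of $a$ has height $m$. Then this element is $\phi(a)\Psi$ if $\phi$ has
height $m$, and it is $0$ if $\phi$ has smaller height. Taking for $m$ the largest height
that occurs in the second factor of a tensor proves injectivity.

For surjectivity, let $0\ne\Phi\in\cV(\boldsymbol\ell)$. Let $m$ be the largest height of
a weight $\gamma$ with $\cA_\gamma\Phi\ne0$. In height $m$, the map $a\mapsto a\Phi$ takes
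its values in $\cV^I$. It vanishes on $\cI+\cJ$, so by Corollary~\ref{cor:pres} it is given
by an element of $\cV^I\otimes\mathcal T$. Subtracting the image of this element from
$\Phi$ gives $0$ or lowers $m$. This proves the claim.

Thus $\mathcal T$ has character $\Theta_\La/\Theta_0$. The map $\xi\mapsto t(\xi\,\cdot)$
is an isomorphism from $Z^\La(\beta)$ to $\mathcal T_\beta$ of degree
$(\beta|\beta)-2(\La|\beta)$. This completes the proof of Theorem~\ref{th:center}, and
with it the proof of Theorem~\ref{th:main}. \qed

\begin{thebibliography}{99}

\bibitem{Br08} J. Brundan, \emph{Centers of degenerate cyclotomic Hecke algebras and
parabolic category $\mathcal O$}, Represent. Theory \textbf{12} (2008).

\bibitem{Br16} J. Brundan, \emph{On the definition of Kac-Moody $2$-category},
Math. Ann. \textbf{364} (2016).

\bibitem{CL} S. Cautis and A. Lauda, \emph{Implicit structure in $2$-representations of
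quantum groups}, Selecta Math. \textbf{21} (2015).

\bibitem{DM} V. Dotsenko and S. Mozgovoy, \emph{DT invariants from vertex algebras},
arXiv:2108.10338.

\bibitem{FS} B. Feigin and A. Stoyanovsky, \emph{Quasi-particles models for the
representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.

\bibitem{Geo} G. Georgiev, \emph{Combinatorial constructions of modules for
infinite-dimensional Lie algebras, I. Principal subspace}, J. Pure Appl. Algebra
\textbf{112} (1996).

\bibitem{Hau} T. Hausel, \emph{Kac's conjecture from Nakajima quiver varieties},
Invent. Math. \textbf{181} (2010).

\bibitem{Hu} J. Hu, \emph{On the centers of cyclotomic quiver Hecke algebras},
arXiv:1707.02534.

\bibitem{HL} J. Hu and H. Lin, \emph{On the center conjecture for the cyclotomic KLR
algebras}, Int. Math. Res. Not. (2023), no.~22, 19266--19305.

\bibitem{HMSW} J. Hu, A. Mathas, L. Shi and B. Webster, \emph{The center conjecture for
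cyclotomic Hecke algebras and cohomology of quiver varieties}, arXiv:2610.25101.

\bibitem{HS} J. Hu and L. Shi, \emph{Piecewise dominant sequences and the cocenter of the
cyclotomic quiver Hecke algebras}, arXiv:2206.05953.

\bibitem{JN} S. Jindal and A. Negu\c t, \emph{The loop-nilpotent cohomological Hall
algebra}, arXiv:2607.23544.

\bibitem{KK} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest weight modules
via Khovanov-Lauda-Rouquier algebras}, Invent. Math. \textbf{190} (2012).

\bibitem{Kas} M. Kashiwara, \emph{Biadjointness in cyclic Khovanov-Lauda-Rouquier
algebras}, arXiv:1111.5898.

\bibitem{KL09} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification
of quantum groups I}, Represent. Theory \textbf{13} (2009).

\bibitem{KL11} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification
of quantum groups II}, Trans. Amer. Math. Soc. \textbf{363} (2011).

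\bibitem{MW} D. Muthiah and A. Weekes, \emph{Coulomb branches, quantized zastavas, Kac
polynomials, and shuffle algebras}, arXiv:2607.24711.

\bibitem{QR} H. Queffelec and D. Rose, \emph{Sutured annular Khovanov-Rozansky homology},
Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem{Roi} M. Roitman, \emph{Combinatorics of free vertex algebras},
J. Algebra \textbf{255} (2002).

\bibitem{R08} R. Rouquier, \emph{$2$-Kac-Moody algebras}, arXiv:0812.5023.

\bibitem{SVV} P. Shan, M. Varagnolo and E. Vasserot, \emph{On the center of quiver Hecke
algebras}, Duke Math. J. \textbf{166} (2017).

\bibitem{Web} B. Webster, \emph{Centers of KLR algebras and cohomology rings of quiver
varieties}, arXiv:1504.04401.

\end{thebibliography}

\end{document}
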